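\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{The failure of Manin's conjecture for Fano varieties
over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\P{\text{\bf P}}
\def\F{\text{\bf F}}
\def\A{\text{\bf A}}
\def\arrow{\rightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

Manin's conjecture predicts the number of rational points on a smooth
Fano variety $X$ over a global field $k$. Let $H$ be a height for
$-K_X$, and let $\rho$ be the Picard number. In its current form, the
conjecture asserts that if $X(k)$ is not thin, then there is a thin
subset $T$ such that
$$N(X-T,B):=\#\{P\in X(k)-T: H(P)\leq B\}$$
grows like $B(\log B)^{\rho-1}$, with a leading constant specified by
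Peyre \cite{FMT, BM, Peyre95, Peyre03, Peyre12}. (A set is thin if it is
covered by finitely many lower-dimensional subvarieties and the images of
the rational points of finitely many covers of degree at least 2.)

At first one expected that $T$ could be taken to lie in a proper closed
subset. Batyrev and Tschinkel disproved that with the 5-fold
$\sum x_iy_i^3=0$ in $\P^3\times\P^3$ \cite{BT}, and Peyre then proposed
allowing thin sets. There is good evidence for that proposal in
characteristic zero. Browning and Heath-Brown verified it for a quadric
bundle where a dense thin set must be removed \cite{BHB}. Lehmann,
Sengupta, and Tanimoto showed that all the subvarieties and covers that
have a geometric reason to carry too many points contribute only a thin
set \cite{LST}.

In characteristic $p$, Beheshti, Lehmann, Riedl, and Tanimoto found weak
del Pezzo surfaces with unexpectedly large dominant families of rational
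curves, coming from inseparable covers \cite{BLRT}. So inseparable covers
should be allowed in the definition of a thin set, and we allow them
throughout. See \cite{LTp} for a recent account of the conjecture over
function fields. Inseparable covers also appear in Bernasconi and
Valloni's work relating rational points to the failure of Kodaira
vanishing \cite{BV}, and in Waldron and Witaszek's Fano 4-fold with no
free rational curve \cite{WW}. Lehmann and Tanimoto recently gave a
counterexample to Manin's conjecture for the wider class of almost Fano
varieties \cite{LTalmost}.

We show that the conjecture is false for smooth Fano varieties over every
global function field, whichever thin set is removed. Even the exponent
of $B$ is wrong, by an arbitrarily large amount. To our knowledge, these
are the first counterexamples to the thin set version among smooth Fano
varieties.

The starting point is Totaro's observation that infinite families of
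projective homogeneous varieties with non-reduced stabilizer are Fano.
He used that to disprove Kodaira vanishing for Fano varieties in every
positive characteristic \cite{Totaro}. We use another such family, the
hypersurfaces $\sum x_iy_i^q=0$ in $\P^n\times \P^n$, where $q$ is a power
of $p$ and $3\leq q\leq n$. They are rational and satisfy weak
approximation. Nonetheless, every thin set misses at least a constant
times $B^{(n-1)/(n+1-q)}$ points of height at most $B$
(Theorem \ref{hom}). The smallest case is the Batyrev-Tschinkel 5-fold
itself, in characteristic 3. The conjecture also fails in Picard
number 1, for the Fermat hypersurface of degree $q+1$ in $N$ variables
over $\F_{q^2}(t)$, whenever $q+2\leq N\leq 2q-4$
(Theorem \ref{fermat}).

For the homogeneous examples over a rational function field, we also find
what should be removed instead. It is the set of solutions of a system of
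{\it differential }equations, namely Wronskians. For $n>q$, the remaining
points obey Manin's conjecture, with Peyre's constant
(Theorem \ref{peyre}). On the other hand, Peyre's alternative proposal of
counting only free points gives the wrong answer here
(Theorem \ref{free}).

As with Totaro's examples, the dimension grows with $p$. His questions
about large characteristic are not answered here. We end by stating their
analog for rational points, along with some other problems.

\section{Thin sets and inseparable families of linear spaces}
\label{thin}

This section gives a criterion for a family of subvarieties to have too
many points outside every thin set.

Let $k$ be a global field of characteristic $p>0$. A variety means an
integral separated scheme of finite type over $k$. A subset of $X(k)$ is
{\it thin }if it lies in a finite union of sets $g(Y(k))$, where
$g\colon Y\arrow X$ is a morphism of varieties which is either not
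dominant, or dominant and generically finite of degree at least 2. We do
not require $g$ to be separable or $Y$ to be geometrically integral.

Give projective space the height $H(a)=\prod_v\max_i|a_i|_v$. For
$m\geq 2$, the number of points of $\P^{m-1}(k)$ of height at most $B$
lies between two positive multiples of $B^m$
\cite[section 2.5]{Serre}, \cite{Wan}. A line bundle on a projective
variety determines a height up to a bounded factor. On a Fano variety, we
always use the height for $-K_X$.

\begin{theorem}
\label{criterion}
Let $X$ be a smooth Fano variety over $k$, let $M$ be a $k$-rational
variety, and let $m\geq 2$. Let $e\colon M\times \P^{m-1}\arrow X$ be a
dominant morphism which embeds each fiber $\P^{m-1}$, and let $\iota$ be
the degree of $e^*(-K_X)$ on these fibers. Suppose that $k(X)$ is
algebraically closed in $k(M\times\P^{m-1})$. Then for every thin set
$T\subset X(k)$, there is a $c>0$ such that
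$$N(X-T,B)\geq cB^{m/\iota}$$
for all large $B$. In particular, $X(k)$ is not thin.
\end{theorem}

If $e$ is separable, then the normal bundle of a general fiber is
generically generated by sections, and so $m\leq \iota$. Thus we want $e$
to be inseparable, and yet not to factor through any inseparable cover of
$X$. Field extensions of that kind go back to Mac Lane \cite{MacLane};
see Schr\"oer \cite{Schroer} for their geometry.

\begin{proof}
Let $g_i\colon Y_i\arrow X$ be the dominant morphisms used to cover $T$.
Choose an element $\theta_i$ of $k(Y_i)$ which is not in $k(X)$. Its monic
minimal polynomial $f_i$ over $k(X)$ has degree at least 2. There is a
dense open subset $X_0$ of $X$ which misses the images of the non-dominant
morphisms, such that the coefficients of each $f_i$ are regular on $X_0$
and $\theta_i$ is regular on $g_i^{-1}(X_0)$. For a point $P$ of $X_0$,
write $f_{i,P}$ for the specialization of $f_i$ at $P$. If $P$ is in
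$X_0(k)\cap T$, then some $f_{i,P}$ has a root in $k$.

Each $f_i$ remains irreducible over $k(M\times \P^{m-1})$, because the
coefficients of a monic factor are algebraic over $k(X)$. The field
$k(M\times \P^{m-1})$ is purely transcendental over $k$. Hilbert's
irreducibility theorem holds over $k$ for all irreducible polynomials,
separable or not \cite[Proposition 12.4.3 and Theorem 13.4.2]{FJ}. So
there is a $k$-point $(\mu,s_0)$ of $M\times\P^{m-1}$ whose image $P$ is in
$X_0$, with every $f_{i,P}$ irreducible over $k$.

For each $i$, there is a place $v$ such that $f_{i,P}$ has no root in the
completion $k_v$. If $f_{i,P}$ is separable, this follows from
Chebotarev's theorem, since a transitive permutation group on at least two
letters contains an element with no fixed point. If $f_{i,P}$ is
inseparable, then any place will do, since $k_v$ is separable over $k$.
Moreover, having no root in $k_v$ is an open condition on monic
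polynomials of given degree, by local compactness of $k_v$. So there is a
nonempty finite set $S$ of places and an open neighborhood $U$ of $s_0$ in
$\prod_{v\in S}\P^{m-1}(k_v)$ such that $e(\mu,s)$ is in $X_0(k)-T$ for
every $k$-point $s$ in $U$.

The group $GL(m,k)$ is dense in $\prod_{v\in S}GL(m,k_v)$, which acts
transitively on the compact space $\prod_{v\in S}\P^{m-1}(k_v)$. So
finitely many translates of $U$ by $GL(m,k)$ cover that space. Each
translation changes heights by a bounded factor. Therefore $U$ contains at
least a constant times $B^m$ rational points of height at most $B$, for $B$
large. Since $H(e(\mu,s))$ is at most a constant times $H(s)^{\iota}$, the
theorem follows.
\end{proof}

We check the hypothesis on function fields as follows.

\begin{lemma}
\label{closed}
Let $Z\arrow Y$ be a dominant morphism of varieties over $k$.

(1) Suppose that $Z\arrow Y$ is defined over $\F_p$, that its geometric
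generic fiber is irreducible (possibly non-reduced), and that no nonzero
rational 1-form on $Y$ pulls back to zero on $Z$. Then $k(Y)$ is
algebraically closed in $k(Z)$.

(2) Suppose that $k(Y)$ is algebraically closed in $k(Z)$. Let
$Y'\arrow Y$ be a smooth morphism of varieties such that
$Z'=Z\times_Y Y'$ is a variety. Then $k(Y')$ is algebraically closed in
$k(Z')$.
\end{lemma}

\begin{proof}
(1) By irreducibility, the algebraic closure of $k(Y)$ in $k(Z)$ is purely
inseparable over $k(Y)$. If it is bigger than $k(Y)$, then some
$a\in k(Y)$ is a $p$th power in $k(Z)$ but not in $k(Y)$. Then $da$ is a
nonzero element of the kernel of
$\Omega^1_{k(Y)/\F_p}\arrow \Omega^1_{k(Z)/\F_p}$. Since the morphism is
defined over $\F_p$, both modules split compatibly as the sum of the forms
relative to $k$ and the multiples of $\Omega^1_{k/\F_p}$. The map is
injective on both summands, a contradiction.

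(2) Let $R$ be a smooth $k(Y)$-algebra with fraction field $k(Y')$.
Integral closure commutes with smooth base change \cite[Tag 03GG]{Stacks},
and so $R$ is integrally closed in $R\otimes_{k(Y)}k(Z)$. The latter ring
is a normal domain with fraction field $k(Z')$. So $R$ is integrally
closed in $k(Z')$, which gives the result.
\end{proof}

\section{Homogeneous Fano varieties with too many rational points}
\label{homsection}

Fix a power $q>1$ of $p$. For a vector $a=(a_i)$, write $a^{[j]}$ for the
vector $(a_i^{q^j})$, and write $a\cdot b=\sum a_ib_i$. For $n\geq 2$, let
$$X_{n,q}=\{(x,y)\in \P^n\times\P^n: x\cdot y^{[1]}=0\}.$$
The group $SL(n+1)$ acts on $y$ by the standard representation and on $x$
by the Frobenius twist of its dual. This makes $X_{n,q}$ a homogeneous
variety with non-reduced stabilizer, as studied by Haboush and Lauritzen
\cite{HL}. It is a Zariski locally trivial $\P^{n-1}$-bundle over the
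second factor. So it is smooth and rational, with dimension $2n-1$ and
Picard number 2. By adjunction,
$$-K_{X_{n,q}}=O(n,n+1-q).$$
Thus $X_{n,q}$ is Fano exactly when $q\leq n$.

\begin{theorem}
\label{hom}
Let $k$ be a global field of characteristic $p$, let $q\geq 3$ be a power
of $p$, and let $n\geq q$. Let $X$ be the smooth Fano variety $X_{n,q}$
over $k$. For every thin set $T\subset X(k)$, there is a $c>0$ such that
$$N(X-T,B)\geq cB^{(n-1)/(n+1-q)}$$
for all large $B$. The exponent is greater than 1, and so Manin's
conjecture fails for $X$.
\end{theorem}

Taking $n=q$ gives the exponent $q-1$. In particular, there are
counterexamples of dimension $2p-1$ for $p\geq 3$, and of dimension 7 for
$p=2$. By contrast, Manin's conjecture holds for flag varieties with
reduced stabilizer, with no exceptional set at all \cite{FMT, Peyre12}.

\begin{proof}
Let $m=n-1$, which is at least 2. Let $M$ be the variety of tuples
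$(x,y_1,\ldots,y_m)$ of vectors in $A^{n+1}$ such that $x\neq 0$, the $y_j$
are linearly independent, and
$$x\cdot y_j^{[1]}=0\quad\text{for }1\leq j\leq m.$$
This is the complement of the zero section in a rank-2 vector bundle over
an open subset of affine space. So $M$ is rational. Define
$e\colon M\times\P^{m-1}\arrow X$ by
$$e(x,y_1,\ldots,y_m;s)=([x],[s_1y_1+\cdots+s_my_m]).$$
This embeds each $\P^{m-1}$, and $-K_X$ has degree $\iota=n+1-q$ there. By
Theorem \ref{criterion}, it suffices to show that $e$ is dominant and that
$k(X)$ is algebraically closed in $k(M\times\P^{m-1})$.

Let $Y$ be the variety of pairs $(x,y_1)$ of nonzero vectors with
$x\cdot y_1^{[1]}=0$. On the chart $s_1=1$, the morphism $e$ is the
automorphism of $M\times A^{m-1}$ that replaces $y_1$ by $\sum s_jy_j$,
followed by the projections
$$M\times A^{m-1}\arrow M\arrow Y\arrow X.$$
The first and last projections give purely transcendental extensions. So
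we only have to check the hypotheses of Lemma \ref{closed}(1) for
$M\arrow Y$.

Over an algebraic closure of $k(Y)$, the equation $x\cdot y_j^{[1]}=0$ has
the same solutions as the linear equation $x^{[-1]}\cdot y_j=0$. The
solutions form a vector space $L$ of dimension $n>m$. So the geometric
generic fiber of $M\arrow Y$ is, as a topological space, a nonempty open
subset of $L^{m-1}$. Thus $M\arrow Y$ is dominant, and that fiber is
irreducible.

A rational 1-form on $Y$ can be written as $\alpha=a\cdot dx+b\cdot dy_1$
with $a,b\in k(Y)^{n+1}$. The only relation among the coordinate
differentials on $Y$ is $y_1^{[1]}\cdot dx=0$. On $M$, the relations are
$y_j^{[1]}\cdot dx=0$ for $1\leq j\leq m$. So if $\alpha$ pulls back to
zero, then $b=0$ and
$$a\wedge y_1^{[1]}\wedge\cdots\wedge y_m^{[1]}=0$$
on the whole generic fiber of $M\arrow Y$. Suppose that $a$ is not a
multiple of $y_1^{[1]}$. The hyperplane $L^{[1]}=x^{\perp}$ has image of
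dimension at least $n-2=m-1$ modulo the span of $a$ and $y_1^{[1]}$. So we
can choose $y_2,\ldots,y_m$ in $L$ to make this wedge product nonzero, a
contradiction. Therefore $a$ is a multiple of $y_1^{[1]}$, and $\alpha=0$.
\end{proof}

\section{Failure of Manin's conjecture for Fermat hypersurfaces}

We now give examples of Picard number 1, at the cost of assuming that
$q\geq 7$. Let $r=\lfloor N/2\rfloor$. Use coordinates $(u,v,w)$ on
$\P^{N-1}$, where $u$ and $v$ are vectors of length $r$ and the single
coordinate $w$ is omitted if $N$ is even. Let
$$f(u,v,w)=u^{[1]}\cdot v+u\cdot v^{[1]}+w^{q+1}.$$
The partial derivatives of $f$ are the $q$th powers of the coordinates, and
so the hypersurface $f=0$ is smooth. Its anticanonical bundle is
$O(N-q-1)$. All nondegenerate Hermitian forms of rank $N$ over $\F_{q^2}$
are equivalent. So this is the Fermat hypersurface of degree $q+1$ when $k$
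contains $\F_{q^2}$.

\begin{theorem}
\label{fermat}
Let $k$ be a global field of characteristic $p$, let $q$ be a power of $p$,
and suppose that $q+2\leq N\leq 2q-4$. Let $X$ be the smooth Fano
hypersurface $f=0$ in $\P^{N-1}$ over $k$. For every thin set
$T\subset X(k)$, there is a $c>0$ such that
$$N(X-T,B)\geq cB^{(\lfloor N/2\rfloor-2)/(N-q-1)}$$
for all large $B$. The exponent is greater than 1, and so Manin's
conjecture fails for $X$.
\end{theorem}

It is classical that these hypersurfaces contain unusually many linear
spaces; see Cheng \cite{Cheng}. Our family is a variant of Shioda's
unirational parametrization \cite{Shioda}, which itself factors through an
inseparable cover and therefore produces only a thin set of points.

\begin{proof}
Let $m=r-2$ and $\iota=N-q-1$. The assumptions say that $m>\iota\geq 1$.
We will use that, over an algebraically closed field, a linear subspace
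which is preserved by $a\mapsto a^{[2]}$ is defined over $\F_{q^2}$. In
particular, for a general vector $z$ of length $r$, any $r$ consecutive
terms of the sequence $z^{[-1]},z^{[1]},z^{[3]},\ldots$ are linearly
independent.

Let $Z$ be the variety of pairs $(z,u)$ in $A^r\times A^r$ such that
$z^{[1]},z^{[3]},\ldots,z^{[2m-1]}$ are linearly independent and
\begin{equation}
\label{chain}
u\cdot z^{[1]}=u\cdot z^{[3]}=\cdots=u\cdot z^{[2m-1]}=0.
\end{equation}
It is a rank-2 vector bundle over an open subset of $A^r$, and hence is
rational. The main step is to show that the projection
$u\colon Z\arrow A^r$ is dominant, with $k(u)$ algebraically closed in
$k(Z)$.

Work over an algebraic closure $\Omega$ of $k(u)$. Taking roots turns
(\ref{chain}) into $m$ linear equations in $z$. So the solutions form a
linear subspace $L$ of $\Omega^r$ of dimension at least 2. We claim that for
every nonzero $a\in\Omega^r$,
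\begin{equation}
\label{wedge}
a\wedge z^{[1]}\wedge z^{[3]}\wedge\cdots\wedge z^{[2m-1]}\neq 0
\quad\text{for general }z\in L.
\end{equation}

For $0\leq j<m$, let $L_j=L^{[2j+1]}$. These are subspaces of the
hyperplane $u^{\perp}$. Suppose that $L_j$ is contained in
$W=L_0+\cdots+L_{j-1}$ for some $j\geq 1$. Then $W^{[2]}\subset W$, and so
$W$ is defined over $\F_{q^2}$. Hence $u$ is orthogonal to a nonzero vector
over $\F_{q^2}$, which is absurd. So no $L_j$ is contained in the sum of
the earlier ones. It follows that for every nonempty set $J$ of indices,
$$\dim \sum_{j\in J}L_j\geq \dim L+|J|-1\geq |J|+1.$$
The image of this sum in $\Omega^r/\Omega a$ has dimension at least $|J|$.
Rado's theorem says that finitely many subspaces, any $l$ of which span a
space of dimension at least $l$, contain linearly independent
representatives \cite{Rado}. So there are vectors $z_j\in L_j$ with
$a\wedge z_0\wedge\cdots\wedge z_{m-1}\neq 0$.

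Now choose a basis $e_i$ for $L$, and write $z=\sum\lambda_ie_i$. The left
side of (\ref{wedge}) is
$$\sum_{i_0,\ldots,i_{m-1}}
\lambda_{i_0}^{q}\lambda_{i_1}^{q^3}\cdots\lambda_{i_{m-1}}^{q^{2m-1}}\;
a\wedge e_{i_0}^{[1]}\wedge e_{i_1}^{[3]}\wedge\cdots\wedge
e_{i_{m-1}}^{[2m-1]}.$$
The monomials in $\lambda$ are all different, by uniqueness of expansions
in base $q$. By the previous paragraph and multilinearity, at least one has
a nonzero coefficient. That proves (\ref{wedge}).

In particular, the geometric generic fiber of $Z\arrow A^r$ is, as a
topological space, a nonempty open subset of $L$. So the morphism is
dominant, and that fiber is irreducible. The relations among the coordinate
differentials on $Z$ are $z^{[2j+1]}\cdot du=0$ for $0\leq j<m$. If a
rational 1-form $a\cdot du$ on $A^r$ pulls back to zero, then $a$ is in the
span of these vectors $z^{[2j+1]}$ on the whole generic fiber, and
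(\ref{wedge}) gives that $a=0$. By Lemma \ref{closed}(1), $k(u)$ is
algebraically closed in $k(Z)$.

Next, we construct the family of linear spaces. The function
$u^{[1]}\cdot z=(u\cdot z^{[-1]})^q$ is not identically zero on $Z$, since
$z^{[-1]},z^{[1]},\ldots,z^{[2m-1]}$ are independent for general $z$. Shrink
$Z$ so that this function and the first coordinate of $z$ are units. Let
$Y$ be the open subset $u\neq 0$ of the affine cone over $X$. It is smooth
over $A^r$, because $\partial f/\partial v_i=u_i^q$. Let
$M=Z\times_{A^r}Y$. We can write $v$ uniquely as $v'+bz$, where $b$ is a
scalar and $v'$ has first coordinate zero. Since $u\cdot z^{[1]}=0$,
$$f(u,v,w)=f(u,v',w)+b\,(u^{[1]}\cdot z).$$
So the equation $f=0$ determines $b$, and $M$ is the product of $Z$ with an
affine space. Thus $M$ is a rational variety. By Lemma \ref{closed}(2),
$k(Y)$ is algebraically closed in $k(M)$.

For $1\leq j\leq m-1$, the vector $\xi=z^{[2j]}$ satisfies
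$$u^{[1]}\cdot \xi=(u\cdot z^{[2j-1]})^q=0\quad\text{and}\quad
u\cdot\xi^{[1]}=u\cdot z^{[2j+1]}=0.$$
So adding a linear combination of these $m-1$ independent vectors to $v$
does not change $f$. Therefore the formula
$$e(z,u,v,w;s)=\bigg[s_0u,\; s_0v+\sum_{j=1}^{m-1}s_jz^{[2j]},\;
s_0w\bigg]$$
defines a morphism $M\times\P^{m-1}\arrow X$ which embeds each fiber
linearly. On the chart $s_0=1$, it is an automorphism of $M\times A^{m-1}$
followed by the projections to $M$, $Y$, and $X$. So $e$ is dominant and
$k(X)$ is algebraically closed in $k(M\times\P^{m-1})$. Theorem
\ref{criterion} completes the proof.
\end{proof}

\section{An exceptional set defined by differential equations}
\label{diff}

We return to $X=X_{n,q}$, now with $2\leq q\leq n$, and take
$k=\F_Q(t)$, where $Q$ is a power of $p$. In this case we can say exactly
which points are responsible for the failure.

A point $(x,y)$ of $X(k)$ is a morphism $\P^1\arrow X$ over $\F_Q$. Let $d$
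and $h$ be the degrees of $x$ and $y$, and let $D=nd-qh$. We use the
anticanonical height
$$H(x,y)=Q^{nd+(n+1-q)h}=Q^{D+(n+1)h}.$$
Define the {\it rank }of $(x,y)$ to be the dimension over $k^q$ of the span
of the coordinates of $x$. It lies between 1 and $q$. Write
$$x=\sum_{j=0}^{q-1}t^ja_j^{[1]}$$
with $a_j\in k^{n+1}$. The rank is the dimension of the span of the $a_j$.
It is also the rank of the Wronskian matrix formed by the Hasse derivatives
of $x$ of orders $0,\ldots,q-1$, since those are obtained from the
$a_j^{[1]}$ by a triangular change of variables.

\begin{theorem}
\label{strata}
For $1\leq r\leq q$, the number of points of $X(k)$ of rank $r$ and height
at most $B$ is
$$O\big(B^{(n+1-r)/(n+1-q)}(\log B)^{n+1}\big).$$
If $r<n$, it is at least a positive constant times $B^{(n+1-r)/(n+1-q)}$
for large $B$.
\end{theorem}

The points of rank 1 form a thin set. They come from the usual flag
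variety $a\cdot y=0$ by the inseparable morphism
$(a,y)\mapsto (a^{[1]},y)$. So the exponent in Theorem \ref{hom} is
optimal.

To state the next result, recall Peyre's prediction \cite{Peyre12}. For
$l\geq 2$, let
$$c_l=Q^l(1-Q^{-l})(1-Q^{1-l})/(Q-1).$$
The Tamagawa number of $X$ depends only on the number of points of $X$ over
finite fields. So it is the same as for $\P^{n-1}\times\P^n$, namely
$\tau=c_nc_{n+1}$, if we omit the powers of $\log Q$. The effective cone of
$X$ is spanned by $O(1,0)$ and $O(0,1)$, and the Brauer group contributes
nothing. The prediction is that there should be about $\tau Q^{D+(n+1)h}$
points of each bidegree $(d,h)$ outside the exceptional set. Precisely, the
height zeta function of the remaining points should satisfy
\begin{equation}
\label{prediction}
\sum H(P)^{-s}\sim \frac{\tau}{n(n+1-q)(\log Q)^2(s-1)^2}
\quad\text{as }s\arrow 1^{+}.
\end{equation}

\begin{theorem}
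\label{peyre}
Suppose that $n>q$. The number of points of rank $q$ and bidegree $(d,h)$ is
$O(Q^{D+(n+1)h})$, and it is asymptotic to $\tau Q^{D+(n+1)h}$ as
$\min(d,h)\arrow\infty$. So the points of rank $q$ satisfy
(\ref{prediction}).
\end{theorem}

Both proofs sort the points $y$ by the splitting type of a vector bundle.
All implied constants depend only on $n$, $q$, and $Q$. A point $y$ of
degree $h$ is equivalent to the subbundle
$E_y=\ker(y\colon O^{n+1}\arrow O(h))$ on $\P^1$. Consider any bundle
$$E=\oplus_{i=1}^nO(-b_i),\qquad b_1\leq\cdots\leq b_n,\qquad
\textstyle\sum b_i=h,$$
and define
$$\delta=\sum_{i<j}(b_j-b_i),\qquad
\epsilon=\sum_i\max(qb_i-d,0).$$
The triangular automorphisms show that $|\Aut E|\geq Q^{\delta}$. Let
$\nu(E)$ be the number of points $y$ with $E_y\cong E$. It is zero unless
$b_1\geq 0$, in which case there are $Q^{(n+1)(h+n)}$ maps
$E\arrow O^{n+1}$. Hence
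\begin{equation}
\label{county}
\nu(E)\leq Q^{(n+1)(h+n)}/|\Aut E|=O(Q^{(n+1)h-\delta}).
\end{equation}

Let $\Fr$ be the absolute $q$th power Frobenius of $\P^1$. Given $y$ with
$E_y\cong E$, the points $x$ of degree $d$ with $x\cdot y^{[1]}=0$ are the
nowhere vanishing sections, modulo $\F_Q^*$, of
$$(\Fr^*E)(d)=\oplus_i O(d-qb_i).$$
This bundle has degree $D$. So
\begin{equation}
\label{countx}
\text{the number of such points $x$ is at most }Q^{n+D+\epsilon}.
\end{equation}
The rank of $x$ can be computed from its coordinates in the Frobenius
pullback of any basis for the generic fiber of $E$. If $d<qb_r$, then $x$
lies in the first $r-1$ summands. Therefore,
\begin{equation}
\label{rank}
\text{if $x$ has rank $r$, then }d\geq qb_r.
\end{equation}

\begin{proof} (Theorem \ref{strata})
For $x=(1,t,\ldots,t^{r-1},0,\ldots,0)$, the solutions $y$ over $k$ are given
by $y_0=\cdots=y_{r-1}=0$. They form a $\P^{n-r}$ on which $-K_X$ has degree
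$n+1-q$. That gives the lower bound.

For the upper bound, fix $d$ and $E$ with $b_1\geq 0$ and $d\geq qb_r$. Let
$\sigma=\sum_{i>r}(b_i-b_r)$. Then $\epsilon\leq q\sigma$,
$\delta\geq r\sigma$, and $\sigma\leq h$. So $\epsilon-\delta\leq (q-r)h$. By
(\ref{county}) and (\ref{countx}), the number of points with these
invariants is $O(Q^{D+(n+1)h}Q^{(q-r)h})$. If they have height at most $B$,
then the first factor is at most $B$, and $Q^h\leq B^{1/(n+1-q)}$. Finally,
there are $O((\log B)^{n+1})$ choices for $(d,b_1,\ldots,b_n)$. In view of
(\ref{rank}), that proves the theorem.
\end{proof}

\begin{lemma}
\label{mobius}
Let $V$ be a vector bundle of rank $l\geq 2$ on $\P^1$ over $\F_Q$ whose
summands all have degree at least 1. The proportion of sections of $V$ that
vanish nowhere is $(1-Q^{-l})(1-Q^{1-l})$. So there are exactly
$c_lQ^{\deg V}$ of them modulo $\F_Q^*$.
\end{lemma}

\begin{proof}
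Let $N_j$ be the number of nonzero sections of $V(-j)$. For $j\leq 2$, we
have $N_j=Q^{\deg V+l-jl}-1$. Sort the nonzero sections by their divisor of
zeros. The zeta function of $\P^1$ is $1/((1-T)(1-QT))$, and so M\"obius
inversion gives $N_0-(Q+1)N_1+QN_2$ nowhere vanishing sections.
\end{proof}

We also use the adelic form of Siegel's mean value theorem
\cite{Siegel, Weil}. Let $\A$ be the adeles of $k$, with the Haar measure
such that $\A/k$ has volume 1. Let $G^1$ be the subgroup of $GL(n,\A)$ where
$|\det|=1$, and give $G^1/GL(n,k)$ its invariant probability measure.

\begin{theorem}
\label{siegel}
For $l<n$ and a nonnegative Borel function $\varphi$ on $(\A^n)^l$,
$$\int_{G^1/GL(n,k)}\sum \varphi(ga_1,\ldots,ga_l)\, dg
=\int_{(\A^n)^l}\varphi,$$
where the sum is over all linearly independent $l$-tuples in $k^n$.
\end{theorem}

(This is Weil's integration formula for the action of $SL(n)$ on independent
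$l$-tuples. The group and the stabilizer both have Tamagawa number 1, and
the dependent tuples have codimension at least 2.)

\begin{proof} (Theorem \ref{peyre})
For any bundle $E$ of rank $n$ and degree $-h$, let $\psi(E)$ be the number
of nowhere vanishing sections of $(\Fr^*E)(d)$ of rank $q$, modulo $\F_Q^*$.
We want to estimate $\sum_E\nu(E)\psi(E)$.

We first compute the average of $\psi$. The map
$$\Psi\colon (\A^n)^q\arrow \A^n,\qquad
\Psi(a_0,\ldots,a_{q-1})=\sum t^ja_j^{[1]}$$
is an isomorphism of topological groups, because $1,t,\ldots,t^{q-1}$ is a
basis for $k$ over $k^q$. It takes $(k^n)^q$ onto $k^n$, and so it preserves
measure. It takes the independent $q$-tuples onto the vectors of rank $q$,
and $\Psi(ga)=g^{[1]}\Psi(a)$ for $g\in GL(n,\A)$.

Describe bundles by adelic matrices $g$, so that $\Fr^*E$ corresponds to
$g^{[1]}$. The bundles of degree $-h$ come from one coset of $G^1$, and the
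invariant measure gives $E$ a weight proportional to $1/|\Aut E|$. The
adelic vectors that are integral for $(\Fr^*E)(d)$ have volume $Q^{D+n}$, by
Riemann-Roch. The fraction of them that are nonzero modulo every place is
$\prod_v(1-Q^{-n\deg v})=(1-Q^{-n})(1-Q^{1-n})$. Since $q<n$, Theorem
\ref{siegel} applies and gives that
\begin{equation}
\label{mean}
\sum_E\frac{\psi(E)}{|\Aut E|}=c_nQ^D\sum_E\frac{1}{|\Aut E|}.
\end{equation}

Next, suppose that $b_1\geq 1$, and choose a map $E\arrow O^{n+1}$ one
summand at a time. Suppose that the first $i-1$ summands form a subbundle.
The quotient $V$ is globally generated of rank $n+2-i$. Also,
$H^0(O(b_i)^{n+1})$ maps onto $H^0(V(b_i))$, because $b_i\geq b_j$ for $j<i$.
By Lemma \ref{mobius}, the probability that the first $i$ summands form a
subbundle depends only on $n$, $i$, and $Q$. So there is a constant
$\kappa>0$ such that $\nu(E)$ is equal to
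$$\nu_0(E):=\kappa\, Q^{(n+1)h}/|\Aut E|$$
whenever $b_1\geq 1$. For all $E$, both $\nu(E)$ and $\nu_0(E)$ are
$O(Q^{(n+1)h-\delta})$.

It remains to show that the bundles with $b_1\leq 0$ are negligible. For
fixed $h$, there are $O((j+1)^n)$ splitting types with $\delta\leq j$. If
$b_1\leq 0$, then $\delta\geq b_n-b_1\geq h/n$. Using Lemma \ref{mobius} for
$O(h)^{n+1}$, it follows that
\begin{equation}
\label{mass}
\sum_E\nu_0(E)=\sum_E\nu(E)+o(Q^{(n+1)h})=(c_{n+1}+o(1))Q^{(n+1)h}
\end{equation}
as $h\arrow\infty$.

For the sums weighted by $\psi$, we can assume by (\ref{rank}) that
$b_q\leq d/q$. By (\ref{countx}), both $\nu(E)\psi(E)$ and
$\nu_0(E)\psi(E)$ are $O(Q^{D+(n+1)h-\gamma})$, where
$$\gamma=\delta-\epsilon=\sum_{i<j\leq q}(b_j-b_i)
+\sum_{i\leq q<j}\big(\min(b_j,d/q)-b_i\big)+\sum_{q<i<j}(b_j-b_i).$$
Every term is nonnegative. Since $n>q$, we get that
$$\gamma\geq \min(b_n,d/q)-b_1\quad\text{and}\quad
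\gamma\geq b_n-b_{q+1}.$$
Suppose that $\gamma\leq j$. If $b_n\leq d/q$, then all the $b_i$ are within
$j$ of $h/n$. Otherwise, $b_1,\ldots,b_q$ are within $j$ of $d/q$; once
these are chosen, the others have a given sum and are within $j$ of each
other. So there are $O((j+1)^n)$ types with $\gamma\leq j$, uniformly in $d$
and $h$. Therefore $\sum_EQ^{-\gamma}$ is bounded, which proves the first
statement of the theorem.

If $b_1\leq 0$, then $\gamma\geq\min(h/n,d/q)$. So these types contribute
$o(Q^{D+(n+1)h})$ as $\min(d,h)\arrow\infty$. By (\ref{mean}) and
(\ref{mass}), it follows that
$$\sum_E\nu(E)\psi(E)=c_nQ^D\sum_E\nu_0(E)+o(Q^{D+(n+1)h})
=(\tau+o(1))Q^{D+(n+1)h}.$$
Summing over $d$ and $h$ gives (\ref{prediction}), because the bidegrees with
$\min(d,h)$ bounded contribute only $O(1/(s-1))$.
\end{proof}

\section{Free points}

Peyre suggested a second way to remove accumulating points, based on the
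slopes of the tangent space \cite{Peyre17}. Over $\F_Q(t)$, any such cutoff
discards the points $g\colon\P^1\arrow X$ which are not {\it free}, where
free means that $g^*T_X$ is globally generated. Sawin showed that the
cutoff can keep too many points, so that a thin set must be removed as well
\cite{Sawin}. In our examples it keeps too few, and no further removal can
correct that. We keep the notation of section \ref{diff}.

\begin{theorem}
\label{free}
Let $2\leq q\leq n$. As $s\arrow 1^{+}$, the height zeta function of the free
points of $X_{n,q}$ over $\F_Q(t)$ is asymptotic to $(n+1-q)/(n+1)$ times
Peyre's prediction (\ref{prediction}).
\end{theorem}

\begin{corollary}
\label{lines}
Let $n=q$. The points of $X_{n,q}$ over $\F_Q(t)$ that lie on no rational
curve of anticanonical degree 1 contribute asymptotically at most $1/(n+1)$
times Peyre's prediction.
\end{corollary}

Thus the assumption $n>q$ in Theorem \ref{peyre} is needed.

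\begin{proof} (Theorem \ref{free})
The differential of $x\cdot y^{[1]}$ does not involve $dy$. So $T_X$ is the
direct sum of the pullback of $T_{\P^n}$ from the second factor and the
relative tangent bundle over that factor. The first summand is globally
generated. The second pulls back to $(\Fr^*E_y)(d)/O$ on $\P^1$. Since
$H^1(\P^1,O)=0$, the point $(x,y)$ is free exactly when $(\Fr^*E_y)(d)$ is
globally generated, that is, when $d\geq qb_n$.

In particular, there are no free points with $D<0$. By (\ref{countx}), there
are $O(Q^{D+(n+1)h})$ free points of each bidegree. Suppose that $h\geq 1$.
By Lemma \ref{mobius}, there are $c_{n+1}Q^{(n+1)h}$ points $y$, and each one
with $d>qb_n$ gives exactly $c_nQ^D$ free points. The others have
$\delta\geq b_n-h/n\geq D/(nq)$. By (\ref{county}), their proportion tends to
zero as $D\arrow\infty$, uniformly in $h$. So the number of free points of
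bidegree $(d,h)$ is asymptotic to $\tau Q^{D+(n+1)h}$ as $D\arrow\infty$.

For fixed $h$, the number $D$ runs through one residue class modulo $n$. The
zeta function of the free points is therefore asymptotic to
$$\tau\sum_{h\geq 0}Q^{(1-s)(n+1)h}
\sum_{\substack{D\geq 0\\ D\equiv -qh \bmod n}}Q^{(1-s)D}
\sim\frac{\tau}{n(n+1)(\log Q)^2(s-1)^2}.$$
Comparing with (\ref{prediction}) gives the result.
\end{proof}

\begin{proof} (Corollary \ref{lines})
Let $(x,y)$ have rank $r$, and write $x=\sum t^ja_j^{[1]}$. The $k$-points of
$X$ over $x$ are the solutions of the linear equations $a_j\cdot y=0$, and so
they form a $\P^{n-r}$. If $r<n$, then $(x,y)$ lies on a line in this space,
which has anticanonical degree $n+1-q=1$. If $r=n$, then $d\geq qb_n$ by
(\ref{rank}), and so $(x,y)$ is free. Now apply Theorem \ref{free}.
\end{proof}

\section{Open questions}

The exceptional set in Theorem \ref{peyre} is not thin in $X$ for $q\geq 3$,
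but it lies in a proper closed subset of the Weil restriction of $X$ from $k$
to $k^q$. Let $X$ be any smooth separably rationally connected Fano variety
over a global function field. Is there a power $q$ of $p$ and a thin set $T$
in the Weil restriction to $k^q$ such that $N(X-T,B)=O(B^{1+\epsilon})$ for
all $\epsilon>0$? Corollary \ref{lines} suggests that the leading constant
would still need a correction in general.

None of our examples is Frobenius split, by Fedder's criterion
\cite{Fedder}. So the thin set version of Manin's conjecture may still hold
for globally F-regular Fano varieties. Likewise, Totaro asked whether Fano
varieties of a given dimension satisfy Kodaira vanishing in large
characteristic \cite[section 6]{Totaro}, and one can ask the same about
Manin's conjecture. Our results say nothing against the conjecture over
number fields.

\end{document}
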